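\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Tight Bounds for Deterministic Parallel String Matching over a Binary Alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We are given a binary pattern of length $m$ and a binary text of length $2m$, and we want to decide in parallel whether the pattern occurs in the text. Breslauer and Galil proved that $m$ processors need time $\Omega(\log\log m)$ when the alphabet is unbounded, and left the case of a fixed alphabet open. We show that their bound holds for two letters, for every deterministic CRCW PRAM algorithm, with no restriction on the instructions, the word size or the memory. With $p$ processors the complexity is $\Theta(\lceil m/p\rceil+\log\log_{\lceil 1+p/m\rceil}2p)$. As an application of the method, we show that AND/OR circuits of constant depth $d$ for string matching need $m^{1+1/(2^{d-1}-1)-o(1)}$ gates. This rules out the linear-size depth-3 circuits asked about by Golovnev, G\"o\"os, Reichman and Shinkar. A matching construction shows that the depth needed for size $m^{1+\varepsilon}$ is $\Theta(\log(1/\varepsilon))$.
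\end{abstract}

\section{Introduction}

We are given a pattern $P$ of length $m$ and a text $T$ of length $2m$, both over $\{0,1\}$, and we want to decide whether $P$ occurs in $T$. We call this problem \emph{binary string matching}. We ask how fast it can be solved deterministically on a concurrent-read concurrent-write parallel random access machine (CRCW PRAM) with $p$ processors.

For a general alphabet, whose letters are accessed by comparisons, Breslauer and Galil~\cite{BG90,BG92} showed that the answer is\footnote{Logarithms are in base 2 unless a base is shown. Throughout, $m$ is larger than a suitable absolute constant.}
\begin{equation}\label{eq:BG}
\Theta\bigl(\lceil m/p\rceil+\log\log_{\lceil 1+p/m\rceil}2p\bigr),
\end{equation}
which is $\Theta(\log\log m)$ for $p=m$. Their lower bound needs many distinct letters, and they asked whether a fixed alphabet allows a faster algorithm~\cite{BG93}. There was reason to think that it might. Finding a maximum obeys the same bound in the comparison model~\cite{Val75}, yet takes constant time for integers from a polynomial range~\cite{FRW88}. String matching itself takes constant time with linearly many processors if the pattern has been preprocessed~\cite{Gal95} or if the text is polynomially longer than the pattern, and constant expected time if randomization is allowed~\cite{CGGPR97}.

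In this paper we answer the question by showing that \eqref{eq:BG} is also the complexity of binary string matching (Theorem~\ref{thm:pram}). The lower bound holds for non-uniform machines with arbitrary local computation, unbounded words and unbounded memory. In particular, binary string matching is a total Boolean function that linearly many processors compute in constant expected time without error, but only in time $\Theta(\log\log m)$ deterministically.

We know of no earlier non-constant lower bound for $m$ processors over a fixed alphabet. The general lower bounds for polynomially many processors~\cite{BH89} do not apply, since $m^2$ processors solve the problem in constant time. Those of Chaudhuri~\cite{Cha93} and of Chaudhuri and Radhakrishnan~\cite{CR96} concern functions that cannot be made constant by fixing few input bits. String matching is made constant by fixing $O(\sqrt m)$ bits: start $P$ with $\lceil\sqrt m\rceil$ zeros and put a one at every $\lceil\sqrt m\rceil$-th position of $T$.

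Our proof keeps the growing modulus of the adversary of~\cite{BG92}. We replace its answers to comparisons by random restrictions~\cite{Ajt83,FSS84} that are constant on residue classes. These restrictions simplify most of the processors, and we deal with the remaining ones by explicit choices.

As an application, we consider circuits of AND and OR gates of unbounded fan-in. Golovnev, G\"o\"os, Reichman and Shinkar~\cite{GGRS19} raised the problem of proving a superlinear lower bound for string matching at small depth beyond 2, and asked whether linear size is possible at depth 3, or even at unrestricted depth. We prove that every constant depth $d$ needs $m^{1+1/(2^{d-1}-1)-o(1)}$ gates, and that linear size needs depth $\Omega(\log\log m)$ (Theorem~\ref{thm:circuit}). We also show that the exponential dependence on $d$ is the right one (Theorem~\ref{thm:upper}). We do not settle the question for unrestricted depth.

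\section{Tools and Preliminaries}

This section collects the definitions and lemmas used later. We fix
\[
k=\lceil(\log m)^{1/3}\rceil,\qquad K=2^{k^2}.
\]
Thus $\log m\le k^3$ and $K=m^{o(1)}$, while $K$ eventually exceeds any quantity of the form $2^{O(k)}$. Intervals are intervals of integers.

\subsection{Strings, periods and restrictions}

Strings are indexed from 0. A string $x$ has \emph{period} $q\ge1$ if $x[i]=x[i+q]$ whenever both sides are defined. An \emph{occurrence} is a number $s\in[0,m]$ with $T[s..s+m-1]=P$.

For the lower bounds we derive both inputs from a single binary string $x[0..2m]$, by setting
\[
P=x[0..m-1],\qquad T=x[1..2m].
\]
We call $x$ \emph{periodic} if it has a period $q\le m$. In that case $q-1$ is an occurrence. We call $x$ \emph{unmatched} if there is no occurrence. We will only use that an algorithm accepts all periodic strings and rejects all unmatched ones.

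A \emph{restriction} $\rho$ of \emph{modulus} $q\le m$ gives each residue class of $[0,2m]$ modulo $q$ a label from $\{0,1,*\}$. Classes labelled $*$, and the positions in them, are \emph{free}. The others are \emph{fixed}. We denote by $C(\rho)$ the set of strings $x$ in which every fixed position holds the label of its class. Note that free positions vary independently of each other, even within one class. Setting all of them to 0 gives a string of period $q$, which we call the \emph{zero completion} of $\rho$.

A function with arbitrary range is a \emph{$k$-junta on $C(\rho)$} if its value on $C(\rho)$ is determined by some set of at most $k$ free positions. It remains a $k$-junta if more positions are fixed.

\begin{lemma}\label{lem:prime}
Let $R\in[2,m]$, let $V\subseteq[0,2m]$, and let $\pi$ be a uniformly random prime in $(R,2R]$. The probability that two distinct elements of $V$ are congruent modulo $\pi$ is at most $2|V|^2\log^2(2m)/R$.
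\end{lemma}
\begin{proof}
There are at most $|V|^2/2$ positive differences, and each has at most $\log(2m)$ prime divisors. By the classical Chebyshev-type estimate, the interval $(R,2R]$ contains at least $R/(3\log(2R))$ primes.
\end{proof}

The next lemma says that a few positions cannot decide the answer.

\begin{lemma}\label{lem:extend}
Let $\rho$ be a restriction of modulus $q$ with at least $K$ free classes, and let $\alpha$ be an assignment to a set $J$ of at most $k$ free positions.
\begin{enumerate}
\item Some unmatched string in $C(\rho)$ agrees with $\alpha$.
\item If $2Kq\le m$, some periodic string in $C(\rho)$ agrees with $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, fill the free positions outside $J$ with independent uniform bits. Every class meets $[0,m)$, so at least $K-k$ of these random positions lie in $[0,m)$. Fix a shift $s\in[1,m+1]$ and reveal $x$ from right to left. Each random position $i<m$ satisfies $x[i]=x[i+s]$ with conditional probability $1/2$. Hence $P$ occurs in $T$ with probability at most $(m+1)2^{k-K}<1$.

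For the second part, Lemma~\ref{lem:prime} with $R=K$ gives a prime $\pi\le 2K$ modulo which the elements of $J$ are distinct. For each $j\in J$, give the value $\alpha(j)$ to the whole class of $j$ modulo $q\pi$. Set the other free positions to 0. The resulting string lies in $C(\rho)$ and has period $q\pi\le m$.
\end{proof}

\subsection{Decision lists and sunflowers}

A \emph{term} is a conjunction of literals on distinct variables, which we view as a set of literals. A \emph{list} is a finite sequence of terms, each with at most $2k$ literals. The \emph{value} of a list on an input is the index of the first satisfied term, or $\infty$ if there is none.

A \emph{sunflower} is a family of at least two distinct sets whose pairwise intersections all equal one set, the \emph{core}. Removing the core from the members leaves the \emph{petals}. We use the lemma of Erd\H{o}s and Rado.\footnote{It is often stated for sets of size exactly $w$. Padding every set with private new elements gives the form used here.}

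\begin{lemma}[\cite{ER60}]\label{lem:sunflower}
A family of more than $w!\,h^w$ distinct sets of size at most $w$ contains a sunflower with $h+1$ members.
\end{lemma}

We need a switching lemma whose success depends only on the labels of a small set of variables. The use of sparsification to this end is due to Ajtai and Wigderson~\cite{AW85} and to Gopalan, Meka and Reingold~\cite{GMR13}; see~\cite{LWZ20} for decision lists. We prove the version that we need.

\begin{lemma}\label{lem:kernel}
For every list there are a set $V$ of at most $K^{13}$ of its variables and a set of \emph{good} labellings $V\to\{0,1,*\}$ with the following properties.
\begin{enumerate}
\item On the inputs that agree with the labels $0$ and $1$ of a good labelling, the value of the list is determined by at most $k$ variables, all labelled $*$.
\item Label the variables of $V$ independently, with $*$ with probability $K^{-16}$ and otherwise with a uniform bit. Then the labelling is good with probability at least $1-2m^{-3}$.
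\end{enumerate}
\end{lemma}
\begin{proof}
A repetition of an earlier term is never the first satisfied term, so we ignore repetitions. Let $h=2^{5k}$ and scan the terms in order. We \emph{discard} the current term if some $h$ terms kept so far form a sunflower whose core is contained in it. Otherwise we \emph{keep} it.

The kept terms contain no sunflower with $h+1$ members, since its last member would have been discarded. By Lemma~\ref{lem:sunflower} there are at most $(2kh)^{2k}\le K^{12}$ kept terms. Let $V$ be the set of their variables, so that $|V|\le K^{13}$.

For every core used in a discard, \emph{record} the sunflower of the first discard that used this core. A core is a subset of a kept term, so at most $4^kK^{12}\le K^{13}$ sunflowers are recorded. Every discarded term contains the core of a recorded sunflower whose members all precede it.

Call a labelling good if at most $k$ variables of $V$ are labelled $*$, and every recorded sunflower has a petal all of whose literals are made true by the labels. Consider an input that agrees with a good labelling. If it satisfies a discarded term, then it satisfies the corresponding core and one of the petals, and hence an earlier term. The first satisfied term, if any, is therefore a kept term. So the value of the list is determined by the variables in $V$, which proves the first property.

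For the second property, the probability that more than $k$ variables are labelled $*$ is at most $(K^{13}K^{-16})^{k+1}\le 2^{-3k^3}\le m^{-3}$. Now fix a recorded sunflower. Its petals are disjoint as sets of literals, so each petal shares a variable with at most $2k$ others. We can thus choose at least $h/(2k+1)$ petals on pairwise disjoint sets of variables. Each is made true with probability at least $4^{-2k}$, independently of the others. The probability that some recorded sunflower has no true petal is therefore at most
\[
K^{13}\exp\bigl(-2^k/(2k+1)\bigr)\le 2^{-3k^3}\le m^{-3}.\qedhere
\]
\end{proof}

\subsection{Supporting circuits}

A \emph{circuit} consists of AND and OR gates of unbounded fan-in, and any wire may be negated. Its \emph{size} is the number of gates, and its \emph{depth} is the largest number of gates on a path.\footnote{Negations can be moved to the inputs by doubling the number of gates, without changing the depth.} The rest of this subsection is needed only for the construction in Section~\ref{sec:upper}.

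We write $B$ for a factor $2^{O(\sqrt{\log m})}$, which absorbs all powers of $\log m$. A set of positions is represented by its indicator vector, and a number $s$ by the indicator vector of $\{s\}$. We use two known facts.

\begin{lemma}[\cite{Beh46,CFL83}]\label{lem:behrend}
An interval of $N$ integers can be coloured with $2^{O(\sqrt{\log N})}$ colours so that no three-term arithmetic progression with non-zero difference is monochromatic.
\end{lemma}

\begin{lemma}[\cite{FKPS85,DGS86}]\label{lem:threshold}
For every $u\le\log r+1$, a circuit of depth $O(1)$ and size $r^{O(1)}$ tests whether at least $u$ of $r$ input bits are $1$.
\end{lemma}

The next lemma is a circuit form of the three-party protocol of Chandra, Furst and Lipton~\cite{CFL83}.

\begin{lemma}\label{lem:shift}
Let $\ell=O(m)$. A circuit of constant depth and size $\ell B$ takes a string $z$ of length $\ell$ and a number $s\in[-\ell,\ell]$, and outputs $y[i]=z[i+s]$ for all $i\in[0,\ell)$. Letters out of range count as $0$.
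\end{lemma}
\begin{proof}
Let $\chi$ be a colouring of $[-\ell,3\ell]$ from Lemma~\ref{lem:behrend}. For $i,j\in[0,\ell)$, the numbers $2j-s$, $i+j$, $2i+s$ form a progression with difference $i+s-j$. They have the same colour exactly when $j=i+s$. Hence, with $\gamma$ ranging over the colours,
\[
y[i]=\bigvee_{\gamma}\Bigl([\chi(2i+s)=\gamma]\wedge\bigvee_{j:\,\chi(i+j)=\gamma}\bigl(z[j]\wedge[\chi(2j-s)=\gamma]\bigr)\Bigr).
\]
Each bracketed condition is one OR of bits of the representation of $s$. The innermost conjunction does not depend on $i$. So we need $O(1)$ gates for each pair $(i,\gamma)$ and each pair $(j,\gamma)$.
\end{proof}

On vectors of length $\ell$, the following \emph{basic operations} now take constant depth and $\ell B$ gates. By shifting, we can extract a substring and add or subtract numbers. With $O(1)$ gates per position, we can read a letter, form an interval from its endpoints, find the least or greatest element of a set, and find the first mismatch of two strings. Finally, for a fixed $\lambda$, the \emph{left $\lambda$-isolation} of a set $U$ consists of those $i\in U$ for which $[i-\lambda,i-1]$ misses $U$. The \emph{right $\lambda$-isolation} uses $[i+1,i+\lambda]$ instead. Both take one gate per position. Both are \emph{$\lambda$-spaced}, meaning that distinct elements differ by at least $\lambda$.

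The last tool is a form of Vishkin's deterministic sample~\cite{Vis91}. On a PRAM, such samples were computed in constant time in~\cite{CGGPR97}.

\begin{lemma}\label{lem:sample}
There is a constant $c\ge3$ such that a circuit of constant depth and size $O(r^c\ell)$ does the following. It receives $r$ slots, each empty or holding a binary string of length $\ell$. At least one string is present, and the strings are distinct. It selects one string and lists at most $\log r$ positions, such that every other string differs from the selected one at a listed position.
\end{lemma}
\begin{proof}
For occupied slots $i\ne j$, let $\mu(i,j)$ be the first mismatch of their strings, and let $D_i=\{\mu(i,j):j\ne i\}$. Every other string differs from string $i$ somewhere in $D_i$. In the trie of the strings, $D_i$ is the set of depths of the branching ancestors of leaf $i$. Descending from the root, and taking a child with fewest leaves at each branching node, reaches a leaf with $|D_i|\le\log r$.

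With $O(r^3\ell)$ gates we compute all $\mu(i,j)$ and mark each pair $(i,j)$ for which no $j'<j$ has $\mu(i,j')=\mu(i,j)$. Slot $i$ then has $|D_i|$ marked pairs. Using Lemma~\ref{lem:threshold}, we select the first occupied slot with at most $\log r$ marked pairs. Applying the same lemma to the prefixes of its marks identifies its $u$-th marked pair for each $u\le\log r$, and we output the corresponding positions.
\end{proof}

\section{Parallel String Matching for Binary Strings}

We use the following strong form of the CRCW PRAM. There are $p$ processors with arbitrary sets of states, and any number of cells holding arbitrary values. In one step, each processor reads the cell named by its state. It moves to a new state, which is an arbitrary function of the old state and the value read. It may then write to one cell, the address and value being determined by the new state. If several processors write to a cell, the one of least index succeeds. Initially each input letter is in its own cell, and everything else is independent of the input. The answer appears in a separate output cell. The machine may depend arbitrarily on $m$.

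\subsection{The Breslauer--Galil adversary}

We first recall the idea of~\cite{BG92}; our proof does not rely on its details. The adversary maintains a modulus $q$ whose multiples are still possible periods of the input. When the algorithm presents a round of comparisons, the adversary passes to a multiple of $q$ for which few comparisons join two positions of the same residue class. It answers those comparisons with ``equal'' and commits to the letters of the classes involved. It answers the others with ``unequal''. The modulus grows slowly enough for this to continue for $\Omega(\log\log m)$ rounds.

Over two letters these answers are not available, because $x[i]\ne x[j]$ and $x[j]\ne x[l]$ imply $x[i]=x[l]$. Moreover, the algorithm does not have to compare letters. It can use them as addresses, and a concurrent write can make one cell depend on the whole input.

\subsection{Our binary adversary}

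We begin with an overview. We maintain a restriction on which every state and every cell is a $k$-junta. To follow one step of the machine, we multiply the modulus by a random prime and label the new classes at random. This restriction is far from independent. However, by Lemma~\ref{lem:kernel}, whether a given cell simplifies is decided by the labels of only $m^{o(1)}$ positions. For most primes these positions fall into distinct classes, and their labels are then exactly independent.

Some cells do fail to simplify, for instance a cell that tests the very period we chose. We fix further classes so that all processors that might write to such a cell become constant. A larger prime gives both fewer failures and more classes to spend, and we take it just large enough to pay for the repair. The repair depends on the algorithm, as it must in view of the randomized algorithm of~\cite{CGGPR97}.

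\paragraph{Random refinements}
Let $\rho$ have modulus $q$, and let $R\ge2$ be an integer with $2Rq\le m$. A \emph{random $R$-refinement} $\sigma$ of $\rho$ has modulus $q\pi$, where $\pi$ is a uniformly random prime in $(R,2R]$. Each class modulo $q$ splits into $\pi$ classes modulo $q\pi$. The parts of a fixed class inherit its label. The parts of the free classes are labelled independently, with $*$ with probability $K^{-16}$ and otherwise with a uniform bit. Clearly $C(\sigma)\subseteq C(\rho)$. We say that a list \emph{fails} if its value is not a $k$-junta on $C(\sigma)$.

\begin{lemma}\label{lem:switch}
Every list on the free positions of $\rho$ fails with probability at most $K^{27}/R$.
\end{lemma}
\begin{proof}
Take $V$ from Lemma~\ref{lem:kernel}. It does not depend on $\pi$. Conditioned on any $\pi$ modulo which the elements of $V$ are distinct, their labels have the distribution considered in that lemma. By Lemma~\ref{lem:prime}, the probability of failure is at most $2K^{26}\log^2(2m)/R+2m^{-3}\le K^{27}/R$.
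\end{proof}

\paragraph{Iteration}
We state the accounting separately, because we use it again for circuits. Let $\rho_0$ be the restriction of modulus $K$ in which the class of 0 is free and all other classes are fixed to 0.

\begin{lemma}\label{lem:iterate}
Let $S\ge m$ and $\tau\ge1$ be integers with $S^{1-2^{-\tau}}K^{25\tau}\le m$. For each $t\in[0,\tau]$, let some restrictions be called \emph{$t$-simple}, and assume the following.
\begin{enumerate}
\item The restriction $\rho_0$ is $0$-simple.
\item Let $t<\tau$, let $\rho$ be $t$-simple of modulus $q$, and let $R\ge2$ satisfy $2Rq\le m$. Then a random $R$-refinement of $\rho$ can be made $(t+1)$-simple by fixing some of its free classes, whose expected number is at most $SK^{28}/R$.
\end{enumerate}
Then some $\tau$-simple restriction has at least $K$ free classes and modulus at most $S^{1-2^{-\tau}}K^{25\tau}$.
\end{lemma}
\begin{proof}
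We construct $t$-simple restrictions $\rho_t$, of modulus $q_t$ and with $f_t$ free classes, such that
\begin{equation}\label{eq:inv}
q_t\le S^{1-2^{-t}}K^{24t+1}\qquad\text{and}\qquad f_t\ge q_tK^{-18t-1}.
\end{equation}
Both inequalities hold for $\rho_0$. Given $\rho_t$ with $t<\tau$, let $R=\lceil K^{23}\sqrt{S/f_t}\,\rceil$. Since $f_t\le m\le S$, we have $K^{23}\le R\le 2K^{23}\sqrt{S/f_t}$. By \eqref{eq:inv},
\[
2Rq_t\le 4K^{23}\sqrt{Sq_t}\,\sqrt{q_t/f_t}\le K^{24+9t}\sqrt{Sq_t}\le S^{1-2^{-t-1}}K^{24(t+1)+1}.
\]
The last expression is at most $m$, because $24\tau+1\le25\tau$. So we may take a random $R$-refinement of $\rho_t$, and its modulus always satisfies the first inequality for $t+1$.

The expected number of free classes of the refinement is at least $f_tRK^{-16}$. Since $R^2\ge K^{46}S/f_t$, the expected number that we must then fix is at most $SK^{28}/R\le f_tRK^{-18}$. Hence some outcome gives a $(t+1)$-simple restriction $\rho_{t+1}$ with
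\[
f_{t+1}\ge f_tR\,(K^{-16}-K^{-18})\ge f_tRK^{-17}.
\]
As $q_{t+1}\le2Rq_t$, we get $f_{t+1}/q_{t+1}\ge K^{-18}f_t/q_t$, which gives the second inequality. We also get $f_{t+1}\ge K^6$. Thus $\rho_\tau$ is as required.
\end{proof}

\paragraph{One step of the machine}
Fix a machine with $p$ processors, and let $S=\max(p,m)$. Call $\rho$ \emph{$t$-simple} if, after $t$ steps, the state of each processor and the content of each cell is a $k$-junta on $C(\rho)$. The first assumption of Lemma~\ref{lem:iterate} is clear. To check the second, let $\rho$ be $t$-simple.

On $C(\rho)$, the behaviour of a processor in step $t+1$ is given by a decision tree of depth at most $2k$. The tree first queries the at most $k$ positions that determine the state, and hence the address to be read. It then queries those positions, not yet seen, among the at most $k$ that determine the content of this cell. Each of its at most $4^k$ leaves determines the new state and the write. We identify a leaf with the term that describes its path, and form two kinds of lists.
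\begin{enumerate}
\item The list of a processor consists of the leaves of its tree. Its value determines the new state.
\item A cell has a list if some leaf writes to it. The list starts with all leaves that write to the cell, in order of processor index. It ends with one term for each assignment to the at most $k$ positions that determine the old content. Its value determines the new content.
\end{enumerate}

Now draw a random $R$-refinement $\sigma$. Call a processor \emph{bad} if its own list fails, or if one of its leaves writes to a cell whose list fails. By Lemma~\ref{lem:switch}, a processor is bad with probability at most $(4^k+1)K^{27}/R$. For every bad processor, follow its tree on the zero completion of $\sigma$, and fix to 0 each free class of $\sigma$ that contains a queried position. The expected number of classes fixed in this way is at most
\[
p\cdot2k\cdot(4^k+1)K^{27}/R\le SK^{28}/R.
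\]

We claim that the resulting restriction is $(t+1)$-simple. A bad processor now always reaches the same leaf, so its new state and its write are constant. The new state of any other processor is a $k$-junta, because its list does not fail. The same holds for a cell whose list does not fail. A cell without a list keeps its old content. Finally, consider a cell whose list fails. All processors that can write to it are bad. So either it always receives the same value, or it always keeps its old content, which is a $k$-junta. This proves the claim.

\paragraph{Time analysis}
Assume that the machine solves binary string matching in $\tau\ge1$ steps. We claim that
\begin{equation}\label{eq:main}
S^{1-2^{-\tau}}K^{25\tau}>m.
\end{equation}
Otherwise Lemma~\ref{lem:iterate} gives a restriction $\rho$ with at least $K$ free classes, on which the output is determined by a set $J$ of at most $k$ free positions. The zero completion of $\rho$ is periodic, so it is accepted. By Lemma~\ref{lem:extend}, some unmatched string in $C(\rho)$ agrees with it on $J$. That string is accepted too, a contradiction.

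Since $S\ge m$, inequality \eqref{eq:main} gives $S>m^{1+2^{-\tau}}K^{-25\tau}$. Let $b=\lceil1+p/m\rceil$. We have $b\ge2$ and $2p\le2mb$, so $\log_b2p\le2+\log m/\log b$. There are two cases.
\begin{enumerate}
\item If $\tau>\frac14\log\log m$, then $\log\log_b2p\le\log(2+\log m)=O(\tau)$.
\item Otherwise $2^{-\tau}\log m\ge(\log m)^{3/4}\ge50\tau k^2$, and so $S>m^{1+2^{-\tau-1}}$. Thus $S=p$ and $\log b\ge2^{-\tau-1}\log m$. It follows that $\log\log_b2p\le\log(2+2^{\tau+1})\le\tau+2$.
\end{enumerate}
Lastly, when $P$ and $T$ consist of zeros, the machine must read every letter of $P$, since changing one of them changes the answer. Hence $\tau\ge\lceil m/p\rceil$. The matching upper bound is that of Breslauer and Galil~\cite{BG90,BG92}, which holds for every alphabet. This completes the proof of our main result.

\begin{theorem}\label{thm:pram}
On a CRCW PRAM with $p$ processors, the deterministic time complexity of deciding whether a binary pattern of length $m$ occurs in a binary text of length $2m$ is
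\[
\Theta\bigl(\lceil m/p\rceil+\log\log_{\lceil1+p/m\rceil}2p\bigr).
\]
The lower bound holds for non-uniform machines with priority writes, arbitrary local computation, unbounded words and unbounded memory.
\end{theorem}

The proof gives a little more. First, the doubly logarithmic term survives if the input is packed for free, with up to $K=2^{\Theta(\log^{2/3}m)}$ consecutive letters of $P$ or of $T$ in each cell. Indeed, $\rho_0$ is still $0$-simple in that case. Second, the same term is a lower bound for computing the shortest period of a binary string, since one further step then tells periodic strings from unmatched ones.

\section{Circuits of Small Depth}

In~\cite{GGRS19} it is shown that binary string matching needs $2^{\Omega(\sqrt m)}$ gates at depth 2, has circuits with $O(m^2)$ gates at depth 3, and needs $\Omega(m)$ gates at any depth. We now determine, up to a constant factor, the depth at which size $m^{1+\varepsilon}$ becomes possible.

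\subsection{A superlinear lower bound}

Theorem~\ref{thm:pram} does not directly bound the number of gates, because the usual simulation of a circuit spends one processor per wire. We therefore need another repair, one that fixes only $k$ classes for a gate of any fan-in. As in~\cite{CR96}, we make a gate constant by forcing one of its inputs.

Fix a circuit of depth at most $d$ for binary string matching, where $d\ge2$. Let $S$ be the larger of its size and $m$. The \emph{level} of a gate is the largest number of gates on a path that ends at it. Call $\rho$ \emph{$t$-simple} if every gate of level at most $t$ is a $k$-junta on $C(\rho)$. Every restriction is $0$-simple, so only the second assumption of Lemma~\ref{lem:iterate} needs checking.

Let $\rho$ be $t$-simple. For each gate of level at most $t$, choose a \emph{support}, that is, a set of at most $k$ free positions that determines it. The support of an input letter has at most one position. An OR gate of level $t+1$ gets a list with one term for each incoming wire and each assignment to the support of its source that puts 1 on the wire. For an AND gate we take the assignments that put 0 on the wire. In both cases the value of the list determines the gate.

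Draw a random $R$-refinement $\sigma$. Call a gate of level $t+1$ \emph{bad} if its list fails. Call a gate of level at most $t$ \emph{tangled} if two positions of its support lie in the same class of $\sigma$. By Lemmas~\ref{lem:switch} and~\ref{lem:prime}, each of these events has probability at most $K^{27}/R$. We repair $\sigma$ in two phases.
\begin{enumerate}
\item Fix to 0 every free class that meets the support of a tangled gate. All tangled gates become constant.
\item Treat the bad gates one at a time. If all wires into the current gate are constant under the current restriction, so is the gate. Otherwise take a non-constant wire. Its source is not tangled, so the positions of its support that are still free lie in distinct classes. By fixing these classes we can realize any assignment to those positions, and hence either value on the wire. We choose 1 for an OR gate and 0 for an AND gate. The gate becomes constant.
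\end{enumerate}
The result is $(t+1)$-simple. We fixed at most $k$ classes per bad or tangled gate, and so at most $kSK^{27}/R\le SK^{28}/R$ in expectation.

Now assume that $S^{1-2^{1-d}}K^{25d}\le m$, and apply Lemma~\ref{lem:iterate} with $\tau=d-1$. We obtain a restriction $\rho$ with at least $K$ free classes and modulus at most $mK^{-25}$, so both parts of Lemma~\ref{lem:extend} apply. On $C(\rho)$, every wire into the output gate is a $k$-junta. By De Morgan's laws we may assume that the output is not negated.

If the output gate is an OR, some wire into it carries 1 on the zero completion of $\rho$. By Lemma~\ref{lem:extend} that wire also carries 1 on an unmatched string, which is then wrongly accepted. If the output gate is an AND, take any unmatched string in $C(\rho)$. Some wire into the gate carries 0 on it. By Lemma~\ref{lem:extend} that wire also carries 0 on a periodic string, which is then wrongly rejected.

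The assumption is therefore false. Since $1/(1-2^{1-d})=1+1/(2^{d-1}-1)\le2$, we conclude that
\[
S>m^{1+1/(2^{d-1}-1)}K^{-50d}.
\]
For $d\le\frac14\log\log m$ we have $K^{50d}\le m^{2^{-d}}$, so the right side is at least $m^{1+2^{-d}}$. It exceeds $m$, and hence $S$ is the size of the circuit. We obtain the following theorem.

\begin{theorem}\label{thm:circuit}
For $2\le d\le\frac14\log\log m$, every circuit of depth $d$ for binary string matching has at least
\[
m^{1+1/(2^{d-1}-1)}\cdot2^{-O(d\log^{2/3}m)}\ \ge\ m^{1+2^{-d}}
\]
gates. In particular, depth $3$ needs $m^{4/3-o(1)}$ gates, and size $m(\log m)^{O(1)}$ needs depth $\Omega(\log\log m)$.
\end{theorem}

\subsection{A matching construction}\label{sec:upper}

Let $1/\log m\le\varepsilon\le1/2$ and $\Lambda=\lceil m^{1-\varepsilon}/\log m\rceil$. The circuit marks sparser and sparser sets of positions, using the same local rule in the pattern and in the text, in the manner of locally consistent parsing~\cite{SV94}. From the marks it derives a few \emph{proposals} for an occurrence, and it tests each proposal in full. As in the use of deterministic samples in~\cite{Vis91,Bel15}, the proposals have to be right only when an occurrence exists. Periodic stretches are handled in the usual way, by looking for the place where the period breaks.

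\paragraph{Scales and markings}
With $c$ from Lemma~\ref{lem:sample}, define
\[
\ell_0=1,\qquad \ell_{t+1}=\min\bigl(\Lambda,\ \lceil\ell_t(m/\ell_t)^{1/(c+1)}\rceil\bigr),
\]
and stop when $\ell_t=\Lambda$. While $\ell_t<\Lambda$ we have $m^{\varepsilon}<m/\ell_t\le m^{(c/(c+1))^t}$. So there are $O(\log(1/\varepsilon))=O(\log\log m)$ scales, and $(t+1)\Lambda=o(m)$ throughout.

A \emph{$t$-marking} consists of sets $A\subseteq[0,m)$ and $A'\subseteq[0,2m)$ and an \emph{anchor} $a\in A$, such that:
\begin{enumerate}
\item $A$ and $A'$ are $\ell_t$-spaced.
\item For every occurrence $s$ and every $i\in[3t\Lambda,m-3t\Lambda)$, we have $i\in A$ if and only if $s+i\in A'$.
\item $|a-\lfloor m/2\rfloor|\le3t\Lambda$.
\end{enumerate}
In particular $s+a\in A'$ for every occurrence $s$, and all positions within $5\Lambda$ of $a$ lie in the pattern. Marking all positions, with $a=\lfloor m/2\rfloor$, gives a $0$-marking.

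\paragraph{One stage}
Assume that we have a $t$-marking, and write $\ell=\ell_t$ and $\lambda=\ell_{t+1}$. Let $W=[a,a+2\lambda]$. The \emph{row} of a mark $i\in A\cap W$ is $P[i..i+\lambda-1]$. We distinguish three cases.
\begin{enumerate}
\item The rows are distinct. Lemma~\ref{lem:sample} selects a mark $b\in A\cap W$ and a set $D\subseteq[0,\lambda)$ of $O(\log m)$ positions. Let
\begin{align*}
U&=\{i\in A: i+\lambda\le m,\ P[i+j]=P[b+j]\text{ for all }j\in D\},\\
U'&=\{i\in A': i+\lambda\le2m,\ T[i+j]=P[b+j]\text{ for all }j\in D\}.
\end{align*}
Then $U\cap W=\{b\}$. One of $[b-\lambda,b-1]$ and $[b+1,b+\lambda]$ lies inside $W$, so $b$ belongs to the $\lambda$-isolation of $U$ on that side.
\item Two marks $e$ and $e+\delta$ have equal rows, where $1\le\delta\le2\lambda$. We take the first such pair and let
\begin{align*}
U&=\{i\in[0,m-\delta):P[i]\ne P[i+\delta]\},\\
U'&=\{i\in[0,2m-\delta):T[i]\ne T[i+\delta]\}.
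\end{align*}
Then $U$ misses $[e,e+\lambda)$. If $U$ meets $[e,e+\Lambda)$, let $b$ be its least element there. It belongs to the left $\lambda$-isolation of $U$.
\item As in the second case, but $U$ misses $[e,e+\Lambda)$. We then take the exit described below.
\end{enumerate}
In the first two cases, the new sets are the $\lambda$-isolations of $U$ and $U'$, both on the side just found, and the new anchor is $b$. The new sets are $\lambda$-spaced, and $a\le b\le a+3\Lambda$. For an occurrence $s$ and $i\in[3t\Lambda,m-(3t+2)\Lambda)$, we have $i\in U$ if and only if $s+i\in U'$. Isolation preserves this correspondence except within $\lambda\le\Lambda$ of the ends of that interval. So we have a $(t+1)$-marking.

If we reach the scale $\Lambda$ without an exit, we propose $i-a$ for every $i\in A'$. These $O(m/\Lambda)$ proposals include all occurrences.

\paragraph{The exit}
In the third case, for every occurrence $s$ and all $i\in[0,m-\delta)$, we have $i\in U$ if and only if $s+i\in U'$.

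Assume first that $U$ is not empty. Let $b$ be its first element to the right of $[e,e+\Lambda)$ or, if there is none, its last element to the left. The $\Lambda$ positions next to $b$ on the side facing this interval lie in $[0,m-\delta)$ and miss $U$. So for every occurrence $s$, the position $s+b$ belongs to the $\Lambda$-isolation of $U'$ on that side. We propose $i-b$ for each of the $O(m/\Lambda)$ elements $i$ of this isolation.

Assume now that $U$ is empty, so that $P$ has period $\delta$. The set $[0,2m-\delta)\setminus U'$ has at most two maximal intervals of length at least $3m/4$. For each of them, with left end $v$, we propose the least $s'\in[v,v+\delta)$, if any, such that
\[
s'+a\in A'\qquad\text{and}\qquad T[s'..s'+\delta-1]=P[0..\delta-1].
\]
To see that this suffices, let $s$ be the first occurrence. The interval $[s,s+m-\delta)$ misses $U'$, so it lies in one of the long maximal intervals, say with left end $v$. If $s-\delta\ge v$, then $T[i]=T[i+\delta]$ for all $i\in[s-\delta,s+m-\delta)$, and $s-\delta$ is an earlier occurrence. Hence $s\in[v,v+\delta)$. As $s$ satisfies both displayed conditions, a proposal $s'\in[v,s]$ is made. The interval $[s',s'+m-\delta)$ misses $U'$, so $T[s'..s'+m-1]$ has period $\delta$. Its first $\delta$ letters are those of $P$, so it equals $P$.

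\paragraph{Size and depth analysis}
The circuit evaluates all cases of a stage in parallel and selects the one that applies. To enumerate an $\ell$-spaced set, it cuts the range into blocks of length $\ell$. Each block is either empty or already represents a single number.

A stage makes $O(\log m)$ basic operations on vectors of length $O(m)$, in a constant number of parallel batches. These take $mB$ gates. They include moving the windows of length $O(\lambda)$ that start at $a$, $v$ and $v+a$ to position 0. The remaining work is done inside these windows, on $r=O(\lambda/\ell)$ slots: extracting and comparing the rows, applying Lemma~\ref{lem:sample}, and testing the candidates $s'$. By the choice of the scales, it takes
\[
O(r^c\lambda)\,B=O\bigl((\lambda/\ell)^{c+1}\ell\bigr)B=O(m)\,B
\]
gates. Thus, apart from its proposals, a stage has constant depth and size $mB$.

There are $O((m/\Lambda)\log\log m)$ slots for proposals in all. Each proposal is formed and tested in constant depth with $mB$ gates. The test keeps only the least element of the proposal's vector, rejects unless this element exists and lies in $[0,m]$, shifts $T$, and compares with $P$. The output is the OR of all tests. A test accepts only a true occurrence, so whatever the stages after an exit compute is harmless. If an occurrence exists, we have shown that one is proposed. The circuit is therefore correct, with depth $O(\log(1/\varepsilon))$ and size $m^{1+\varepsilon}B$.

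Finally, let $\varepsilon\ge(\log m)^{-1/4}$. Then $B\le m^{\varepsilon/2}$, so the construction with parameter $\varepsilon/2$ has at most $m^{1+\varepsilon}$ gates. Conversely, consider a circuit of this size and of depth at most $d$, where $d\ge2$. Either $d>\frac14\log\log m$, or Theorem~\ref{thm:circuit} gives $2^{-d}\le\varepsilon$. In both cases $d\ge\log(1/\varepsilon)$. This proves our last theorem.

\begin{theorem}\label{thm:upper}
For $1/\log m\le\varepsilon\le1/2$, binary string matching has circuits of depth $O(\log(1/\varepsilon))$ with $m^{1+\varepsilon}2^{O(\sqrt{\log m})}$ gates. For $(\log m)^{-1/4}\le\varepsilon\le1/2$, the least depth of a circuit for binary string matching with at most $m^{1+\varepsilon}$ gates is $\Theta(\log(1/\varepsilon))$.
\end{theorem}

\end{document}
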